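\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Cb}{\overline{\mathcal C}}
\newcommand{\Wh}{\widehat W}
\newcommand{\Wt}{\widetilde W}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
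\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}
\newenvironment{pf}{\noindent{\bf Proof:} }{\hfill$\Box$\par\medskip}

\title{Vertex operator algebras associated to affine Lie algebras
on all levels above the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $L(k,0)$ be the simple vertex operator algebra associated to an
untwisted affine Lie algebra of any type, where $k+h^\vee$ is any positive
rational number. We prove that all $L(k,0)$-modules are completely
reducible, and we classify the irreducible ones, both by quantum dimensions
and by Lusztig's $a$-function. The second classification extends to the
highest weight modules whose integral root system is as large as that of
$L(k,0)$. We deduce that $L(k,0)$ is rational in the category $\cO$ only if
$k$ is admissible.
\end{abstract}

\section{Introduction}

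Let $\g$ be a finite-dimensional simple Lie algebra with dual Coxeter number
$h^\vee$, and let $L(k,0)$ be the simple vertex operator algebra associated
to $\gh$ on level $k\neq-h^\vee$. Put $\kappa=k+h^\vee$. If $\kappa$ is not a
positive rational number, then $L(k,0)$ is the generalized Verma module
$N(k,0)$ (cf.\ [GK]), so $L(k,\mu)$ is an $L(k,0)$-module for every dominant
integral $\mu$. Complete reducibility holds for $\kappa\notin\Q$, and it
fails in general for $\kappa\in\Q_{<0}$ (cf.\ [KL]).

For $\kappa\in\Q_{>0}$, O.~Per\v se [P] treated type $B_l$ on the admissible
levels $n-l+\frac12$, $n\geq1$. He classified the irreducible
$L(k,0)$-modules and proved complete reducibility. T.~Arakawa [A] did this
for all admissible levels, even in the category $\cO$, and so proved the
conjecture of D.~Adamovi\'c and A.~Milas [AM]. On non-admissible levels,
results of this kind were obtained for special families, such as collapsing
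levels (cf.\ [AKMPP], [CY], [APV], [ALY]). P.~Shan, W.~Yan and Q.~Zhao
conjectured that, on certain non-admissible levels, the irreducible modules
in the block of $L(k,0)$ correspond to a Kazhdan--Lusztig left cell
([SYZ], Conjecture 5.2.1). S.~Jin [J] proved this for type $D$ on level $-1$.
Very recently, generators of the maximal ideal of $N(k,0)$ were found for all
levels [JSW], and the quasi-lisse levels were classified [ADS].

In this paper we consider every $\g$ and every $\kappa\in\Q_{>0}$. We show
that all $L(k,0)$-modules are completely reducible, and that the finitely
generated ones form a ribbon category (Theorem \ref{t.ss}). We then show
that, for dominant integral $\mu$, $L(k,\mu)$ is an $L(k,0)$-module if and
only if
\[
\sum_{\nu}\,[N(k,\nu):L(k,\mu)]\;\dim_q V(\nu)\neq0 ,
\]
where $\dim_q$ is the quantum dimension at $q=e^{\pi i/\kappa}$
(Theorem \ref{t.dim}). The sum is finite, and its coefficients are given by
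Kazhdan--Lusztig polynomials. An equivalent condition is
\[
a(w_\mu)=\#\{\alpha\in\Delta_+\mid(\rho,\alpha)\in\kappa\Z\},
\]
where $w_\mu$ is the element of the integral Weyl group which labels $\mu$,
and $a$ is Lusztig's function. In this form the classification also holds for
all highest weights in $P+\kappa P^\vee$ (Theorem \ref{t.cell}). In
particular, it gives the left cell parametrization predicted in [SYZ], with
no restriction on the type or on the level. Finally, we prove the converse of
the conjecture from [AM]: the category of weak $L(k,0)$-modules from $\cO$ is
semisimple only for admissible $k$ (Theorem \ref{t.conv}). An example of this
failure was given in [KR].

We use no singular vectors. Complete reducibility follows from projectivity
of the vacuum module, the tensor product theory of Y.-Z.~Huang [H], and the
rigidity theorem of P.~Etingof and D.~Penneys [EP]. The same reasoning
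appears for $C_2$-cofinite algebras in [DJX], Proposition 3.4. R.~McRae [Mc]
has extended the rigidity theorem to non-semisimple categories closed under
contragredients, with applications to Kazhdan--Lusztig categories; we do not
use this extension. The classification is modelled on tilting modules for
quantum groups ([An], [O]), which were related to projective $\gh$-modules in
[MY] for $\g=\mathfrak{sl}_2$. We need no equivalence with quantum groups.
Instead we compute the trace of the cyclic braid on $n$ strands, as in the
formula of Rosso and Jones for torus knots [RJ], and extrapolate it to $n=0$.

The classification of $L(k,0)$-modules is thus complete for all noncritical
levels. The classification in the category $\cO$ is not. On non-admissible
levels there can be highest weights outside $P+\kappa P^\vee$, and we do not
determine them.

\section{Tensor categories associated to affine Lie algebras}

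Here we introduce the notation and state the known results used in Section 3.
We assume that $\kappa\in\Q_{>0}$, except in Theorem \ref{t.conv}.

\subsection{Vertex operator algebras $N(k,0)$ and $L(k,0)$}

We identify the Cartan subalgebra $\mathfrak h$ with $\mathfrak h^*$ by the
invariant form for which long roots have square length $2$. Let
$\Delta_+$, $W$, $\rho$ have the usual meaning, let $P\supset P_+$ be the
integral and the dominant integral weights, and let $P^\vee$ be the coweight
lattice. For $\mu\in P_+$, let $V(\mu)$ be the irreducible $\g$-module with
highest weight $\mu$, and write $V(\mu)^*=V(\mu^*)$. Put
$\Sigma=\sum_{w\in W}{\rm sgn}(w)\,w$ and, for $\eta\in P$,
\[
\chi_\eta=\frac{\Sigma e^{\eta+\rho}}{\Sigma e^\rho},\qquad
h_\eta=\frac{(\eta,\eta+2\rho)}{2\kappa}.
\]
Either $\chi_\eta=0$, or $\chi_\eta=\pm\ch V(\nu)$ for some $\nu\in P_+$ with
$h_\nu=h_\eta$. Every $W$-invariant element of $\C[P]$ satisfies
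$\sum b_\eta e^\eta=\sum b_\eta\chi_\eta$.

We write $N(\mu)=N(k,\mu)$ for the generalized Verma module induced from
$V(\mu)$, and $L(\mu)=L(k,\mu)$ for its irreducible quotient. The vertex
operator algebras $N(k,0)$ and $L(k,0)$ (cf.\ [FZ]) are denoted by $\V$ and
$\LL=\V/J$, and their Virasoro operators by $L_n$.

Let $\cK$ be the category of weak $\V$-modules $M$ which are direct sums of
finite-dimensional generalized $L_0$-eigenspaces $M_{(h)}$, with
$M_{(h+n)}=0$ for integers $n\ll0$. The $\V$-modules, also called ordinary
modules, are the objects on which $L_0$ is semisimple. The category $\cK$ is
abelian and has the contragredient duality $M\mapsto M'$. Its irreducible
objects are the $L(\mu)$, $\mu\in P_+$. Since $h_\mu>0$ for
$\mu\in P_+\setminus\{0\}$, all conformal weights are nonnegative, and $\g[t]$
annihilates $M_{(0)}$. Hence
\begin{equation}\label{e.vac}
\Hom(\V,M)=M_{(0)}\qquad(M\in\cK).
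\end{equation}

\subsection{Projective modules}

Let $\cC\subset\cK$ be the subcategory of finitely generated modules. These
are exactly the $C_1$-cofinite objects, because
$C_1(M)=t^{-1}\g[t^{-1}]M$. Let $\cE\subset\cC$ consist of the modules with a
finite filtration whose quotients are of the form $N(\nu)$. Put
$\nabla(\nu)=N(\nu^*)'$. If the degree operator acts as minus the semisimple
part of $L_0$, then $\cK$ becomes a part of the parabolic category $\cO$ on a
positive level, and the standard theory applies.

\begin{prop}[{[RW], [BS]}]\label{p.hw}
(a) Each $L(\mu)$ has a projective cover $\cP(\mu)$ in $\cK$. It lies in
$\cE$, and $N(\nu)$ occurs in it $[N(\nu):L(\mu)]$ times.

(b) A module $Q\in\cC$ lies in $\cE$ if and only if
$\Ext^1(Q,\nabla(\nu))=0$ for all $\nu$. In that case $N(\nu)$ occurs in $Q$
exactly $\dim\Hom(Q,\nabla(\nu))$ times.

(c) The category $\cE$ is closed under kernels of surjections. Each of its
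objects has a finite resolution by finitely generated projective modules.
\end{prop}

For $Q\in\cE$ put $[Q]=\sum_\nu\dim\Hom(Q,\nabla(\nu))\chi_\nu$. By
unitriangularity, the elements
\[
p_\mu=[\cP(\mu)]=\sum_{\nu\in P_+}[N(\nu):L(\mu)]\,\chi_\nu\qquad(\mu\in P_+)
\]
form a basis of $\Z[P]^W$. By (\ref{e.vac}), $\cP(0)=\V$ and $p_0=1$.

\subsection{Tensor products and correlation functions}

\begin{prop}[{[H], [HLZ]}]\label{p.huang}
The category $\cC$ is braided monoidal, with unit $\V$ and twist
$e^{2\pi iL_0}$. For $A,B\in\cC$ there is a logarithmic intertwining operator
$\cY$ whose coefficients span $A\bt B$. It identifies $\Hom(A\bt B,M)$ with
the space of logarithmic intertwining operators of type $\binom{M}{A\;B}$.
\end{prop}

Here $M$ may be any object of $\cK$, since the image of such an operator is
$C_1$-cofinite [Mi]. The universal property has the following consequence.
If $s:S\to Y$ is a surjection in $\cC$, then $1_A\bt s$ is surjective, and
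\begin{equation}\label{e.ker}
\ker(1_A\bt s)=\bigcup_K{\rm im}\,(A\bt K\to A\bt S),
\end{equation}
where $K$ runs over the finitely generated submodules of $\ker s$. Indeed,
modulo this union $\cY$ descends to an intertwining operator on $A\otimes Y$.

Intertwining operators are the same as three-point conformal blocks, and
invariance need only be checked on the currents (cf.\ [HLZ], [FB], Chapter
9). Thus, for $\g_{\rm out}=\g\otimes\C[t,t^{-1},(t-1)^{-1}]$,
\begin{equation}\label{e.three}
\Hom(A\bt B,M')\cong H_0(\g_{\rm out},A\otimes B\otimes M)^*,
\end{equation}
with $A,B,M$ placed at $1,0,\infty$.

We also need $n$ points. For distinct $z_1,\ldots,z_n\in\C$, let
$\mathfrak a_z$ be the Lie algebra of $\g$-valued rational functions which
vanish at $\infty$ and have poles only at the $z_j$. It acts on
$A^{\otimes n}$ by Laurent expansion at the $z_j$. For
$f\in\Hom(A^{\bt n},\nabla(\nu))$ define
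\[
F_f(z)(a_1\otimes\cdots\otimes a_n)=
{\rm pr}\,f\big(\cY(a_1,z_1)\cdots\cY(a_n,z_n){\bf 1}\big),
\]
where ${\rm pr}$ is the projection onto the lowest conformal weight space
$V(\nu)$.

\begin{prop}[{[HLZ], [H]; see also [Mo]}]\label{p.corr}
The series $F_f(z)$ converges for $z_1>\cdots>z_n>0$. It extends
holomorphically to the universal cover of the configuration space of $n$
points in $\C$, and has the following properties.

(a) $F_f(z)$ is $\g$-linear and vanishes on $\mathfrak a_zA^{\otimes n}$.

(b) $\partial F_f/\partial z_j=F_f\circ L_{-1}^{(j)}$ and
$F_f(e^sz)=e^{sh_\nu}F_f(z)\circ(e^{-sL_0})^{\otimes n}$.

(c) Let a braid $\beta$ act on $A^{\bt n}$ through the braiding. Then
$F_{f\beta}$ is the analytic continuation of $F_f$ along $\beta$, with the
arguments permuted accordingly. The standard generators $\sigma_j$ are the
counterclockwise half-turns.
\end{prop}

Part (c) is the commutativity of intertwining operators, applied to two
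adjacent factors.

\begin{prop}[{[EP], Theorem 1.1}]\label{p.EP}
Consider an additive, idempotent complete, $\C$-linear braided monoidal
category with finite-dimensional morphism spaces and $\End({\bf 1})=\C$. Let
$X$ be an indecomposable object. Suppose that ${\bf 1}$ is a direct summand
of $Y\otimes X$ for some $Y$, and that $\dim\End(X^{\otimes n})<n!$ for some
$n$. Then $X$ is rigid.
\end{prop}

\section{Modules for vertex operator algebra $L(k,0)$}

In this section we first prove complete reducibility. We then show that
passing from projective $\V$-modules to $\LL$-modules respects products in
$\Z[P]^W$. This gives a character of $\Z[P]^W$, which we identify with the
quantum dimension.

\subsection{Complete reducibility of $L(k,0)$-modules}

The first lemma is the positive level version of a result from [KL].

\begin{lem}\label{l.flag}
If $A,B\in\cE$, then $A\bt B\in\cE$ and $[A\bt B]=[A][B]$. The functor
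$-\bt B$ preserves short exact sequences in $\cE$.
\end{lem}
\begin{pf}
Suppose first that $A,B,M$ are generalized Verma modules. The algebra
$\g_{\rm out}$ contains functions with arbitrary principal parts at
$1,0,\infty$, and its regular elements are the constants. So
$A\otimes B\otimes M$ is induced from the $\g$-module $E$ which is the tensor
product of the three lowest weight spaces. Its homology is $H_*(\g,E)$, and
$H_1(\g,E)=0$. It follows that the right side of (\ref{e.three}) is exact in
each of $A,B,M\in\cE$.

Apply this to $0\to K\to\cP(\nu)\to N(\nu)\to0$. The map
$\Hom(A\bt B,\cP(\nu)')\to\Hom(A\bt B,K')$ is surjective and $\cP(\nu)'$ is
injective, so $\Ext^1(A\bt B,N(\nu)')=0$. Proposition \ref{p.hw}(b) gives
$A\bt B\in\cE$, and the computation of $H_0$ gives $[A\bt B]=[A][B]$.
Finally, $-\bt B$ is right exact, and graded dimensions are additive by this
formula. Hence it is exact on $\cE$.
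\end{pf}

Let $\Cb$ be the subcategory of objects of $\cC$ annihilated by $J$, and let
$u:\V\to\LL$ be the projection. By (\ref{e.ker}),
\[
A\bt\LL\cong A/JA=:\bar A .
\]
In particular, $u$ induces an isomorphism $\LL\cong\LL\bt\LL$. Therefore $\Cb$
is closed under $\bt$ and has the unit $\LL$, and $A\mapsto\bar A$ is a
braided monoidal functor $\cC\to\Cb$ which preserves twists.

\begin{lem}\label{l.rigid}
Every irreducible $X\in\Cb$ is rigid in $\Cb$.
\end{lem}
\begin{pf}
Since $\LL'\cong\LL$, the action of $\LL$ on $X$ gives a nonzero intertwining
operator of type $\binom{\LL}{X'\;X}$. The resulting map $X'\bt X\to\LL$ is
surjective, because $\LL$ is simple. It splits, because (\ref{e.vac}) shows
that $\Hom(\LL,M)=M_{(0)}$ for $M\in\Cb$.

Let $X=L(\mu)$ and $r=\dim V(\mu)$. Then $X^{\bt n}$ is a quotient of
$Q=N(\mu)^{\bt n}$, and $[Q]=\chi_\mu^n$. The factors $N(\nu)$ of $Q$
satisfy $h_\nu\leq Cn^2$, with $C$ independent of $n$, and their lowest
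weight spaces have total dimension $r^n$. So $Q$ is generated by its subspace
$Q_{\leq Cn^2}$ of conformal weights at most $Cn^2$. The usual bound for
partition functions gives
\[
\dim Q_{\leq Cn^2}\leq r^n\dim\V_{\leq Cn^2}\leq r^ne^{C'n}.
\]
Hence $\dim\End(X^{\bt n})\leq r^{2n}e^{2C'n}<n!$ for large $n$, and
Proposition \ref{p.EP} applies.
\end{pf}

\begin{thm}\label{t.ss}
Let $k+h^\vee\in\Q_{>0}$. Every object of $\cK$ annihilated by $J$ is
completely reducible. In particular, this holds for every $L(k,0)$-module.
The category $\Cb$ is a semisimple ribbon category.
\end{thm}
\begin{pf}
For irreducible $X\in\Cb$, the functor
\[
M\mapsto\Hom(X,M)\cong\Hom(\LL,M\bt X^*)=(M\bt X^*)_{(0)}
\]
preserves surjections in $\Cb$. Now let $M\in\cK$ be annihilated by $J$. Any
surjection $M\to X$ restricts to a surjection on a finitely generated
submodule, so it splits.

If $M\neq0$, it contains a highest weight submodule. The map from this
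submodule to its irreducible quotient splits, so the submodule is
irreducible. If $M$ were larger than its socle, we could apply this to the
quotient by the socle and lift the resulting irreducible submodule to $M$,
which is absurd. Thus $M$ is completely reducible.

So $\Cb$ is semisimple and rigid. For irreducible $X$ we have $X^*\cong X'$,
since $\Hom(X'\bt X,\LL)\neq0$. The twist acts on $X$ and $X'$ by the same
scalar, so $\Cb$ is ribbon.
\end{pf}

Consequently $\overline{\cP(\mu)}=L(\mu)$ if $L(\mu)$ is an $\LL$-module, and
$\overline{\cP(\mu)}=0$ otherwise.

\subsection{Tensor products of projective modules}

We do not assume that a tensor product of projective modules is projective.
The next lemma is sufficient for our purposes.

\begin{lem}\label{l.ext}
Let $Q$ be a tensor product of finitely generated projective objects of
$\cK$. Then $\Ext^i_{\cK}(Q,X)=0$ for all $i>0$ and $X\in\Cb$.
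\end{lem}
\begin{pf}
We first define a product. Let $E,S\in\cE$ and $X,Y\in\cC$, and let
$e\in\Ext^i(E,X)$ and $s\in\Hom(S,Y)$. Represent $e$ by a cocycle
$c:E_i\to X$ on a finite resolution $E_\bullet\to E$ with terms in $\cE$. By
Proposition \ref{p.hw}(c) and Lemma \ref{l.flag}, $E_\bullet\bt S$ is such a
resolution of $E\bt S$. So $c\bt s$ defines a class
\[
e\cup s\in\Ext^i(E\bt S,X\bt Y).
\]
Comparison with a projective resolution shows that this class does not depend
on the choices. The product is bilinear and natural in all variables, and
$(e\cup s)\cup s'=e\cup(s\bt s')$.

We argue by induction on the number of factors. Write $Q=B\bt A$, where $A$
is projective and the lemma holds for $B$. Let $\pi:A\to\bar A$ be the
projection. Choose a surjection $\pi^\dagger:A^\dagger\to\bar A^*$ with
$A^\dagger\in\cC$ projective. As $\V$ is projective, the map
${\rm coev}\circ u:\V\to\bar A\bt\bar A^*$ lifts to
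$\eta:\V\to A\bt A^\dagger$. Put
\begin{gather*}
\varepsilon={\rm ev}\circ(\pi^\dagger\bt\pi):A^\dagger\bt A\to\LL,\qquad
S=(A^\dagger\bt A)\oplus\V,\\
s=(\varepsilon,u):S\to\LL,\qquad g=(\eta\bt1_A,\,-1_A):A\to A\bt S.
\end{gather*}
The zigzag identity for $\bar A$ gives $(1_A\bt s)g=\pi-\pi=0$. The module
$A$ is finitely generated and projective, so (\ref{e.ker}) yields a
projective $R\in\cC$ and maps $r:R\to S$ and $g':A\to A\bt R$ with
\[
sr=0,\qquad g=(1_A\bt r)g'.
\]

Now let $e\in\Ext^i(B\bt A,X)$, where $i>0$ and $X\in\Cb$. Then
\[
(1_B\bt g)^*(e\cup s)=(1_B\bt g')^*(e\cup sr)=0.
\]
Under the identification $X\bt\LL=X$ we have $e\cup u=e$. Hence the last
equation says that
\[
e=(1_B\bt\eta\bt1_A)^*(e\cup\varepsilon)=(1_X\bt{\rm ev})_*(e'\cup\pi),
\]
where $e'=(1_B\bt\eta)^*(e\cup\pi^\dagger)\in\Ext^i(B,X\bt\bar A^*)$. This
group vanishes by the inductive hypothesis, so $e=0$.
\end{pf}

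For $Q\in\cE$ and $f\in\End Q$, put
\[
\tau(f)=\sum_{\nu\in P_+}\tr\big(f\mid\Hom(Q,\nabla(\nu))\big)\,\chi_\nu .
\]
Denote by $\Tr$ and $\dim_{\Cb}$ the categorical trace and dimension in
$\Cb$. Define linear maps $\phi:\Z[P]^W\to K_0(\Cb)$ and $d:\C[P]^W\to\C$ by
\[
\phi(p_\mu)=\text{the class of }\overline{\cP(\mu)},\qquad
d(p_\mu)=\dim_{\Cb}\overline{\cP(\mu)}.
\]

\begin{lem}\label{l.trace}
The maps $\phi$ and $d$ are ring homomorphisms. If $Q$ is as in Lemma
\ref{l.ext} and $f\in\End Q$, then $d(\tau(f))=\Tr\bar f$.
\end{lem}
\begin{pf}
We claim that, for any $Q\in\cE$,
\[
\tau(f)=\sum_{\mu\in P_+}\ \sum_{i\geq0}(-1)^i
\tr\big(f\mid\Ext^i(Q,L(\mu))\big)\,p_\mu .
\]
For projective $Q$, this follows from exactness of $\Hom(Q,-)$ and the
equality $[\nabla(\nu):L(\mu)]=[N(\nu):L(\mu)]$. In general, lift $f$ to a
finite projective resolution and use exactness of $\Hom(-,\nabla(\nu))$ on
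$\cE$.

Let $Q$ be as in Lemma \ref{l.ext}. If $L(\mu)\in\Cb$, the coefficient of
$p_\mu$ reduces to the trace of $\bar f$ on $\Hom(\bar Q,L(\mu))$. The other
$p_\mu$ are killed by $\phi$ and $d$. As $\Cb$ is semisimple, we obtain
$d(\tau(f))=\Tr\bar f$. For $f=1$ we also find that $\phi([Q])$ is the class
of $\bar Q$. Taking $Q=\cP(\mu)\bt\cP(\nu)$ and using Lemma \ref{l.flag}
shows that $\phi$, and hence $d$, is multiplicative.
\end{pf}

\subsection{Classification of irreducible $L(k,0)$-modules}

Fix $\mu\in P_+$. Write $p_\mu=\sum_\eta b_\eta e^\eta$ and
$\theta_\mu=e^{2\pi ih_\mu}$.

\begin{lem}\label{l.knot}
For $n\geq1$, the braid $\beta_n=\sigma_1\cdots\sigma_{n-1}$, acting on
$\cP(\mu)^{\bt n}$, satisfies
\[
\tau(\beta_n)=\theta_\mu^{-1}\sum_\eta b_\eta\,
e^{2\pi ih_{n\eta}/n}\,\chi_{n\eta}.
\]
\end{lem}
\begin{pf}
Let $A=\cP(\mu)$, and choose a filtration $0=A_0\subset\cdots\subset A_r=A$
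with $A_j/A_{j-1}=N(\nu_j)$. Since $A$ is indecomposable,
$h_{\nu_j}\in h_\mu+\Z$. Filter $A^{\otimes n}$ by the sum of the indices.
By partial fractions, $N(\nu_{j_1})\otimes\cdots\otimes N(\nu_{j_n})$ is
freely generated over $U(\mathfrak a_z)$ by its lowest weight space. So
$C_z=A^{\otimes n}/\mathfrak a_zA^{\otimes n}$ is a filtered $\g$-module with
\[
{\rm gr}\,C_z=\bigoplus_{j_1,\ldots,j_n}
V(\nu_{j_1})\otimes\cdots\otimes V(\nu_{j_n}).
\]

For any point $z$ of the universal cover, consider the map
\[
\Hom(A^{\bt n},\nabla(\nu))\to\Hom_\g(C_z,V(\nu)),\qquad f\mapsto F_f(z).
\]
If $F_f(z)=0$, then all derivatives of $F_f$ vanish at $z$ by Proposition
\ref{p.corr}(b). Then $F_f=0$, so ${\rm pr}\circ f=0$, and so $f=0$. The two
spaces have the same dimension by Lemma \ref{l.flag}. Hence the map is
bijective.

Take $z_j=e^{2\pi ij/n}$. Rotation through the angle $2\pi/n$ permutes these
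points cyclically, and it defines a braid $\beta$ conjugate to $\beta_n$. By
Proposition \ref{p.corr}(b) and (c),
\[
F_{f\beta}(z)=e^{2\pi ih_\nu/n}\,F_f(z)\circ\Theta,\qquad
\Theta=(e^{-2\pi iL_0/n})^{\otimes n}\circ\gamma,
\]
where $\gamma$ permutes the tensor factors cyclically. The operator $\Theta$
preserves $\mathfrak a_zA^{\otimes n}$ and the filtration, and it permutes the
summands of ${\rm gr}\,C_z$. Only the summands $V(\nu_j)^{\otimes n}$
contribute to its trace, and on them $\Theta=\theta_\mu^{-1}\gamma$.

For an element $x$ of the simply connected group of $\g$, the trace of
$x\gamma$ on $V(\nu_j)^{\otimes n}$ is $\chi_{\nu_j}(x^n)$. Summing over $j$,
we see that the trace of $\beta$ on $\Hom(A^{\bt n},\nabla(\nu))$ is
$\theta_\mu^{-1}e^{2\pi ih_\nu/n}$ times the coefficient of $\chi_\nu$ in
\[
\sum_\eta b_\eta e^{n\eta}=\sum_\eta b_\eta\chi_{n\eta}.
\]
Since $h_{n\eta}=h_\nu$ whenever $\chi_{n\eta}=\pm\chi_\nu$, the lemma
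follows.
\end{pf}

Define $D:\C[P]^W\to\C$ by
\[
D\Big(\sum_\eta c_\eta e^\eta\Big)=\sum_\eta c_\eta\,e^{2\pi i(\eta,\rho)/\kappa}.
\]
Thus $D(\chi_\nu)$ is the quantum dimension $\dim_qV(\nu)$.

\begin{thm}\label{t.dim}
Let $k+h^\vee\in\Q_{>0}$. The irreducible $L(k,0)$-modules are exactly the
modules
\[
L(k,\mu),\qquad\mu\in P_+,\quad D(p_\mu)\neq0 .
\]
The categorical dimension of such a module is $D(p_\mu)$. The fusion ring is
the quotient of $\Z[P]^W$ by the span of the $p_\mu$ with $D(p_\mu)=0$.
\end{thm}
\begin{pf}
In a ribbon category, the partial trace of the braiding is the twist. Hence
$\Tr\bar\beta_n=\theta_\mu^{\,n-1}d(p_\mu)$, and this also holds when
$\overline{\cP(\mu)}=0$. By Lemmas \ref{l.trace} and \ref{l.knot},
\begin{equation}\label{e.extra}
\sum_\eta b_\eta\,e^{\pi in(\eta,\eta)/\kappa}\,e^{2\pi i(\eta,\rho)/\kappa}\,
d(\chi_{n\eta})=\theta_\mu^{\,n}\,d(p_\mu)
\end{equation}
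for all $n\geq1$.

By the definition of $\chi_{n\eta}$, the sequence $(\chi_{n\eta})_{n\in\Z}$
satisfies the linear recurrence with characteristic polynomial
$\prod_{w\in W}(x-e^{w\eta})$. This polynomial has coefficients in $\Z[P]^W$
and constant term $\pm1$. As $d$ is a ring homomorphism,
$n\mapsto d(\chi_{n\eta})$ is a finite sum of functions $n^j\zeta^n$ with
$\zeta\neq0$, on all of $\Z$. The same is then true for both sides of
(\ref{e.extra}). Two such functions which agree for $n\geq1$ agree on $\Z$.
Setting $n=0$ gives
\[
D(p_\mu)=d(p_\mu).
\]
An irreducible object of a semisimple ribbon category has nonzero dimension
([EGNO], Proposition 4.8.4). So $D(p_\mu)\neq0$ if and only if
$\overline{\cP(\mu)}\neq0$. The last assertion follows from Lemma
\ref{l.trace}.
\end{pf}

For $\lambda\in P$ put
\[
m(\lambda)=\#\{\alpha\in\Delta_+\mid(\lambda+\rho,\alpha)\in\kappa\Z\}.
\]
For $\nu\in P_+$, Weyl's formula gives
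\[
D(\chi_\nu)=\lim_{c\to\kappa}\ \prod_{\alpha\in\Delta_+}
\frac{\sin(\pi(\nu+\rho,\alpha)/c)}{\sin(\pi(\rho,\alpha)/c)}.
\]
Comparing the orders of vanishing, we obtain
\begin{equation}\label{e.m}
m(\nu)\geq m(0),\quad\text{with equality if and only if }D(\chi_\nu)\neq0 .
\end{equation}

\section{Weak $L(k,0)$-modules from category $\cO$}

In this section we express Theorem \ref{t.dim} in terms of cells and extend it
to highest weights in $\Lambda=P+\kappa P^\vee$. These are the weights
$\lambda$ for which every root of $\g$ is the finite part of an integral real
root. We then determine when the category $\cO$ is semisimple, and we return
to type $B_l$.

\subsection{Characters and Kazhdan--Lusztig cells}

For $\lambda\in\Lambda$, let $M(\lambda)$ and $L(\lambda)=L(k,\lambda)$ be the
Verma module and the irreducible module with highest weight
$\hat\lambda=k\Lambda_0+\lambda-h_\lambda\delta$. We write
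$\langle\lambda+\rho,\beta^\vee\rangle$ for the pairing of
$\hat\lambda+\hat\rho$ with a real coroot $\beta^\vee$. The extended affine
Weyl group $\Wt=W\ltimes\kappa P^\vee$ acts on $\Lambda$ by affine maps, and
hence on $\C[\Lambda]$. Put $w\cdot\lambda=w(\lambda+\rho)-\rho$.

The orbit of $\lambda$ under its integral Weyl group contains a unique weight
$\xi$ such that $\langle\xi+\rho,\beta^\vee\rangle\geq0$ for all positive
integral roots $\beta$. We call $\xi$ dominant. Its stabilizer is a finite
standard parabolic subgroup $W_I$, whose longest element we denote by $w_I$.
Let $w_\lambda$ be the longest element with $\lambda=w_\lambda\cdot\xi$. Write
\[
\ch L(\lambda)=\sum_\nu n_\lambda(\nu)\ch M(\nu),\qquad
q_\lambda=\sum_\nu[M(\nu):L(\lambda)]\,e^{\nu+\rho}.
\]
The $q_\lambda$ form a basis of $\C[\Lambda]$, and the functionals
$n_\lambda:e^{\nu+\rho}\mapsto n_\lambda(\nu)$ are dual to it. Let
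$C_w=\sum_yP_{y,w}(1)\,y$ be the Kazhdan--Lusztig basis of the group algebra
of the integral Weyl group.

\begin{prop}[{[KT], Theorem 1.1}]\label{p.KT}
We have $q_\lambda=|W_I|^{-1}C_{w_\lambda}e^{\xi+\rho}$.
\end{prop}

This is the inverted form of the character formula in [KT]. Since
$\ch N(\nu)=\sum_{w\in W}{\rm sgn}(w)\ch M(w\cdot\nu)$, we also have
\begin{equation}\label{e.alt}
\Sigma q_\lambda=p_\lambda\,\Sigma e^\rho\quad(\lambda\in P_+),\qquad
\Sigma q_\lambda=0\quad(\lambda\in P\setminus P_+).
\end{equation}

All $\lambda\in P$ have the same integral Weyl group $\Wh$. It is an
irreducible affine Weyl group, generated by the simple reflections
$s_1,\ldots,s_l$ of $W$ and one further reflection $s_0$. The stabilizer of
$\lambda$ contains $m(\lambda)$ reflections, so $\ell(w_I)=m(\lambda)$ and $m$
is constant on orbits. Every orbit in $P$ meets $P_+$, so (\ref{e.m}) gives
$m(\lambda)\geq m(0)$ on all of $P$.

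Moreover, $\lambda\in P_+$ if and only if $s_jw_\lambda>w_\lambda$ for
$j=1,\ldots,l$. Indeed, $w_\lambda$ makes the positive roots of $W_I$
negative, so $w_\lambda^{-1}\alpha_j$ is positive exactly when
$\langle\lambda+\rho,\alpha_j^\vee\rangle>0$.

Write $y\preceq w$ if every left ideal of $\C[\Wh]$ which is spanned by basis
elements and contains $C_y$ also contains $C_w$. The structure constants of
the Kazhdan--Lusztig basis are nonnegative, so this is the usual left
preorder, and its equivalence classes are the left cells.

\begin{prop}[{[Lu1], [Lu2], [LX]}]\label{p.cells}
Lusztig's function $a:\Wh\to\Z_{\geq0}$ has the following properties.

(a) The $C_w$ with $a(w)\geq j$ span a two-sided ideal $\mathcal I_j$.

(b) If $y\preceq w$ and $a(y)=a(w)$, then $w\preceq y$.

(c) $a(w_I)=\ell(w_I)$. Also, $w_I\preceq w$ if and only if $w$ is the longest
element of $wW_I$.

(d) Every left cell contains an element $y$ with $s_jy>y$ for
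$j=1,\ldots,l$.

(e) $a(w)=0$ only for $w=1$. We have $a(w)=1$ if and only if $w\neq1$ has a
unique reduced expression.
\end{prop}

For (d), [LX] provides such elements in every two-sided cell. They form a
right cell, which meets every left cell of that two-sided cell. Put
$a(\lambda)=a(w_\lambda)$, computed in the integral Weyl group of $\lambda$.
By (a) and (c),
\begin{equation}\label{e.am}
a(\lambda)\geq m(\lambda)\geq m(0)\qquad(\lambda\in P).
\end{equation}

\subsection{Classification of irreducible weak modules}

Let $\cZ$ be the set of $\lambda\in\Lambda$ for which $L(\lambda)$ is a weak
$\LL$-module. Elements of $\Wt$ lift to automorphisms of $\gh$ composed of
automorphisms of $\g$ and spectral flows. Twisting by these preserves weak
$\LL$-modules [Li]. The next lemma uses Arkhipov's twisting functor
(cf.\ [AS]).

\begin{lem}\label{l.twist}
Let $\alpha$ be a simple root of $\gh$, with reflection $s$ and root vectors
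$e,f$. Let $\lambda\in\cZ$, and suppose that $f$ acts injectively on
$L(\lambda)$. Then there is a weak $\LL$-module $T$ from the category $\cO$
such that
\[
\ch T=\sum_\nu n_\lambda(\nu)\ch M(s\cdot\nu).
\]
The element $e$ acts surjectively on $T$, and $L(s\cdot\lambda)$ is a
subquotient of $T$.
\end{lem}
\begin{pf}
Let $M=L(\lambda)$, and let $M_f\supset M$ be its Ore localization at $f$. If
$x$ is an operator on $M_f$ with $(\ad f)^{r+1}x=0$, then
\begin{equation}\label{e.loc}
f^{j+r}xf^{-j}w=\sum_{i=0}^r\binom{j+r}{i}(\ad f)^i(x)\,f^{r-i}w
\qquad(w\in M,\ j\geq0).
\end{equation}
Taking $x\in\g\otimes t^N$ with $N\gg0$ shows that $M_f$ is smooth, and so is
a weak $\V$-module.

Now let $x$ be a mode of a homogeneous vector $v\in J$. By the commutator
formula, $(\ad f)^ix$ is a sum of modes of vectors in $J$. Their conformal
weight is at most that of $v$, and their $\mathfrak h$-weight is shifted by
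$i$ times a root. So $(\ad f)^ix=0$ for large $i$, and the right side of
(\ref{e.loc}) vanishes. Hence $M_f$ is a weak $\LL$-module.

Let $T$ be $M_f/M$ twisted by $s$. Then $e$ acts surjectively on $T$. If $v$
is the highest weight vector of $M$, the class of $f^{-1}v$ is a singular
vector of highest weight $s\cdot\lambda$ in $T$.

The character $\ch(M/fM)=(1-e^{-\alpha})\ch M$ has finite support on each
$\alpha$-string, since this holds for Verma modules. We have
$\ch(M_f/M)=\sum_{j\geq1}e^{j\alpha}\ch(M/fM)$. Apply $s$, and use that the
affine Weyl denominator without its factor $1-e^{-\alpha}$ is $s$-invariant.
This gives the formula for $\ch T$. All the weights $s\cdot\nu$ in it lie
below the dominant weight in the orbit of $s\cdot\lambda$, so $T$ is from the
category $\cO$.
\end{pf}

\begin{lem}\label{l.closed}
(a) Let $\lambda,\lambda'\in P$ lie in one $\Wh$-orbit, with
$w_{\lambda'}\preceq w_\lambda$. If $\lambda\in\cZ$, then $\lambda'\in\cZ$.

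(b) Suppose that $y\in\Wt$ maps the positive integral roots of
$\lambda\in\Lambda$ to positive roots. Then $a(y\cdot\lambda)=a(\lambda)$, and
$y\cdot\lambda\in\cZ$ if and only if $\lambda\in\cZ$.
\end{lem}
\begin{pf}
Let $U$ be the span of the $q_\lambda$ with $\lambda\notin\cZ$. It is the
common kernel of the $n_\lambda$ with $\lambda\in\cZ$. We claim that $U$ is
$\Wt$-stable.

Elements of length zero permute the modules $L(\lambda)$ and preserve $\cZ$,
so they preserve $U$. Let $s$ be a simple reflection of $\gh$, and let
$\lambda\in\cZ$. As $L(\lambda)$ is irreducible, the corresponding $f$ acts on
it either locally nilpotently or injectively. In the first case
$n_\lambda\circ s=-n_\lambda$. In the second case Lemma \ref{l.twist} gives
$n_\lambda\circ s=\sum_{\nu\in\cZ}[T:L(\nu)]\,n_\nu$. In both cases
$n_\lambda\circ s$ vanishes on $U$, which proves the claim.

By Proposition \ref{p.KT}, the part of $U$ supported on one orbit in $P$
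corresponds to a left ideal in $\C[\Wh]C_{w_I}$ spanned by basis elements.
This proves (a). In (b), conjugation by $y$ is an isomorphism of the integral
Coxeter systems, and it sends $w_\lambda$ to $w_{y\cdot\lambda}$. So
$a(y\cdot\lambda)=a(\lambda)$ and $yq_\lambda=q_{y\cdot\lambda}$, and (b)
follows.
\end{pf}

\begin{lem}\label{l.amin}
If $\mu\in P_+\cap\cZ$, then $a(\mu)=m(0)$.
\end{lem}
\begin{pf}
The span of an orbit in $\C[P]$ is isomorphic to $\C[\Wh]C_{w_I}$. Since
$C_{w_I}$ is a multiple of an idempotent, we have
$\mathcal I_jC_{w_I}=\mathcal I_j\cap\C[\Wh]C_{w_I}$. Therefore
$\mathcal I_j\,\C[P]$ is spanned by the $q_\lambda$ with $\lambda\in P$ and
$a(\lambda)\geq j$. Multiplication by an element of $\C[P]^W$ commutes with
$\Wh$, so it preserves this space. Applying $\Sigma$ and (\ref{e.alt}), we
find that
\[
R_j={\rm span}\{p_\nu\mid\nu\in P_+,\ a(\nu)\geq j\}
\]
is an ideal of $\C[P]^W$.

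The ideal $R_{a(0)}$ contains $p_0=1$, so $a(\nu)\geq a(0)$ for all
$\nu\in P_+$. Apply Proposition \ref{p.cells}(c) and (d) to the left cell of
$w_I$, for the orbit of $0$. This gives $\nu\in P_+$ with $a(\nu)=m(0)$. With
(\ref{e.am}) we get $a(0)=m(0)$, as was also shown in [JSW].

Now let $\mu\in P_+\cap\cZ$. The module $\LL$ occurs in $L(\mu)\bt L(\mu^*)$.
By Lemma \ref{l.trace}, $p_0$ occurs in $p_\mu p_{\mu^*}\in R_{a(\mu)}$. So
$a(\mu)\leq a(0)=m(0)$, and (\ref{e.am}) gives equality.
\end{pf}

\begin{thm}\label{t.cell}
Let $\kappa=k+h^\vee\in\Q_{>0}$ and $\lambda\in P+\kappa P^\vee$. Then
$L(k,\lambda)$ is a weak $L(k,0)$-module if and only if
\[
a(\lambda)=\#\{\alpha\in\Delta_+\mid(\rho,\alpha)\in\kappa\Z\}.
\]
In particular, the irreducible weak $L(k,0)$-modules in the block of $L(k,0)$
are the $L(k,w\cdot\xi)$ with $w$ in the left cell of $w_I$. Here $\xi$ is the
dominant weight in $\Wh\cdot0$, and $W_I$ is its stabilizer.
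\end{thm}
\begin{pf}
Choose $y\in\Wt$ with $y\cdot\lambda\in P$. After multiplying $y$ on the left
by an element of $\Wh$, we may assume that it maps positive integral roots to
positive roots. By Lemma \ref{l.closed}(b), it suffices to consider
$\lambda\in P$.

Let $\lambda\in\cZ$. By Proposition \ref{p.cells}(c) and (d), the orbit of
$\lambda$ contains some $\mu\in P_+$ with $w_\mu$ in the left cell of
$w_\lambda$. Lemma \ref{l.closed}(a) gives $\mu\in\cZ$. Then Lemma
\ref{l.amin} gives $a(\lambda)=a(\mu)=m(0)$.

Conversely, let $a(\lambda)=m(0)$. By (\ref{e.am}), $m(\lambda)=m(0)$, so
$a(w_\lambda)=a(w_I)$. Proposition \ref{p.cells}(b) and (c) give
$w_\lambda\preceq w_I$. Choose $\nu\in P_+$ in the orbit of $\lambda$. By
(\ref{e.m}), $D(\chi_\nu)\neq0$. The character $\chi_\nu$ is a linear
combination of the $p_\mu$ with $\mu$ in this orbit, so $D(p_\mu)\neq0$ for
one of them. By Theorem \ref{t.dim}, this $\mu$ lies in $\cZ$. Since
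$w_\lambda\preceq w_I\preceq w_\mu$, Lemma \ref{l.closed}(a) gives
$\lambda\in\cZ$.

The last assertion follows from Proposition \ref{p.cells}(b) and (c).
\end{pf}

\subsection{Complete reducibility in category $\cO$}

Recall that $k$ is admissible if and only if $\kappa\in\Q_{>0}$ and the weight
$0$ is dominant with trivial stabilizer in $\Wh$.

\begin{thm}\label{t.conv}
Let $k\neq-h^\vee$. All weak $L(k,0)$-modules from the category $\cO$ are
completely reducible if and only if $k$ is admissible.
\end{thm}
\begin{pf}
Sufficiency is the theorem of Arakawa [A]. If $\kappa\notin\Q_{>0}$, then
$L(k,0)=N(k,0)$ by [GK], and the Verma module $M(k\Lambda_0)$ is a weak module
which is not completely reducible. So let $\kappa\in\Q_{>0}$, and suppose that
$k$ is not admissible.

We first find a non-dominant weight in $\cZ$. If $0$ is not dominant, we take
$0$. Otherwise its stabilizer is $\{1,s_0\}$, and $m(0)=1$. Choose $s_j$ not
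commuting with $s_0$. Then $\lambda=s_js_0\cdot0=-\alpha_j$ is not dominant
and has $a(\lambda)=1$. So $\lambda\in\cZ$ by Theorem \ref{t.cell}.

Among the pairs $(\lambda,\beta)$ with $\lambda\in\cZ$, $\beta$ a positive
real root and $\langle\lambda+\rho,\beta^\vee\rangle\in\Z_{<0}$, choose one
with $\beta$ of least height. Suppose that $\beta$ is not simple. Take a
simple root $\alpha$ with $(\alpha,\beta)>0$, so that $s_\alpha\beta$ is
positive and has smaller height. Put
$c=\langle\lambda+\rho,\alpha^\vee\rangle$. If $c\notin\Z$, then
$(s_\alpha\cdot\lambda,s_\alpha\beta)$ is such a pair by Lemma
\ref{l.closed}(b). If $c\in\Z_{\geq0}$, then $(\lambda,s_\alpha\beta)$ is one.
If $c\in\Z_{<0}$, then $(\lambda,\alpha)$ is one. Each case contradicts
minimality, so $\beta$ is simple.

Now $f_\beta$ acts injectively on $L(\lambda)$. Let $T$ be the module from
Lemma \ref{l.twist}. If $T$ were completely reducible, then
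$L(s_\beta\cdot\lambda)$ would be a quotient of $T$, and $e_\beta$ would act
surjectively on it. But the $\beta$-string through the highest weight of
$L(s_\beta\cdot\lambda)$ is finite-dimensional, and $e_\beta$ is nilpotent on
that string. Hence $T$ is not completely reducible.
\end{pf}

\subsection{Type $B_l$ on half-integer levels}

Let $\g$ be of type $B_l$, $l\geq2$, and let $k=n-l+\frac12$. Theorems
\ref{t.ss}, \ref{t.dim} and \ref{t.cell} apply to every integer $n\geq1-l$.
In the coordinates $x=\mu+\rho=\sum x_j\epsilon_j$, the reflection $s_0$ is
$x_1\mapsto2\kappa-x_1$, and the fundamental alcove is
$\kappa>x_1>\cdots>x_l>0$.

For $n\geq1$ we have $m(0)=0$. The condition $a(\mu)=0$ for $\mu\in P_+$ means
that $x_1<\kappa$, that is, $(\mu,\epsilon_1)\leq n-\frac12$. This is the
classification from [P]. We write out the list for the first non-admissible
level.

\begin{coro}
In type $B_l$, the irreducible $L(-l+\frac12,0)$-modules are the
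$L(-l+\frac12,\mu)$ with
\[
\mu\in\{t\omega_1,\ t\omega_1+\omega_l\mid t\in\Z_{\geq0}\}
\cup\{\epsilon_1+\epsilon_2\}.
\]
Every $L(-l+\frac12,0)$-module is a direct sum of these.
\end{coro}
\begin{pf}
Here $\kappa=l-\frac12$ and $m(0)=1$. So we look for the $\mu$ such that
$w_\mu$ has a unique reduced expression and this expression begins with $s_0$.
In the Coxeter group of type $\tilde C_l$, the elements with this property are
$s_0s_1s_0$ and the nonempty initial segments of the periodic word
\[
s_0s_1\cdots s_{l-1}s_ls_{l-1}\cdots s_1s_0s_1\cdots .
\]
Each has one right descent, and $m\geq1$ on $P$. So the weights $\mu+\rho$ are
the points of $P$ in the interior of the last wall crossed by the gallery of
one of these words.

For $s_0s_1s_0$, the only such point is $s_0s_1\rho=\rho+\epsilon_1+\epsilon_2$.
The gallery of the periodic word fills the region given by $x_1>x_2$ and
$\kappa>x_2>\cdots>x_l>0$. Every point of $P$ in this region lies on one of
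the walls crossed, again because $m\geq1$. For such points,
$(x_2,\ldots,x_l)$ is $(l-\frac32,\ldots,\frac12)$ or $(l-1,\ldots,1)$. This
gives $\mu=t\omega_1$ and $\mu=t\omega_1+\omega_l$.
\end{pf}

\begin{thebibliography}{AKMPP}
\small
\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, Classification of
quasi-lisse simple affine vertex algebras, arXiv:2611.12723.
\bibitem[AKMPP]{AKMPP} D. Adamovi\'c, V. Kac, P. M\"oseneder Frajria,
P. Papi, O. Per\v se, An application of collapsing levels to the
representation theory of affine vertex algebras, Int. Math. Res. Not. (2020).
\bibitem[ALY]{ALY} D. Adamovi\'c, X. Lin, J. Yang, Tensor category of
$\Z_2$-orbifold of Heisenberg vertex operator algebra and its applications,
arXiv:2604.12120.
\bibitem[AM]{AM} D. Adamovi\'c, A. Milas, Vertex operator algebras associated
to modular invariant representations for $A_1^{(1)}$, Math. Res. Lett. 2
(1995).
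\bibitem[APV]{APV} D. Adamovi\'c, O. Per\v se, I. Vukorepa, A method for
describing the maximal ideal in universal affine vertex algebras at
non-admissible levels, arXiv:2402.14722.
\bibitem[An]{An} H. H. Andersen, Tensor products of quantized tilting modules,
Comm. Math. Phys. 149 (1992).
\bibitem[AS]{AS} H. H. Andersen, C. Stroppel, Twisting functors on $\cO$,
Represent. Theory 7 (2003).
\bibitem[A]{A} T. Arakawa, Rationality of admissible affine vertex algebras in
the category $\cO$, Duke Math. J. 165 (2016), 67--93.
\bibitem[BS]{BS} J. Brundan, C. Stroppel, Semi-infinite highest weight
categories, Mem. Amer. Math. Soc. 293 (2024).
\bibitem[CY]{CY} T. Creutzig, J. Yang, Tensor categories of affine Lie
algebras beyond admissible levels, Math. Ann. 380 (2021).
\bibitem[DJX]{DJX} C. Dong, X. Jiao, F. Xu, On the Haagerup vertex operator
algebras, arXiv:2611.04778.
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, Tensor
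Categories, Amer. Math. Soc., 2015.
\bibitem[EP]{EP} P. Etingof, D. Penneys, Rigidity of non-negligible objects of
moderate growth in braided categories, arXiv:2412.17681.
\bibitem[FB]{FB} E. Frenkel, D. Ben-Zvi, Vertex Algebras and Algebraic Curves,
2nd ed., Amer. Math. Soc., 2004.
\bibitem[FZ]{FZ} I. Frenkel, Y. Zhu, Vertex operator algebras associated to
representations of affine and Virasoro algebras, Duke Math. J. 66 (1992).
\bibitem[GK]{GK} M. Gorelik, V. Kac, On simplicity of vacuum modules, Adv.
Math. 211 (2007).
\bibitem[H]{H} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor categories,
arXiv preprint, 2025.
\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky, L. Zhang, Logarithmic tensor
category theory, I--VIII, arXiv preprints, 2010--2011.
\bibitem[JSW]{JSW} C. Jiang, J. Song, T. Wu, Maximal ideals of universal
affine vertex algebras, arXiv:2612.10317.
\bibitem[J]{J} S. Jin, Subregular affine cells and the level $-1$ vertex
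algebra of type $D$, arXiv:2608.11997.
\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, Characters of irreducible modules
with non-critical highest weights over affine Lie algebras, in:
Representations and Quantizations (Shanghai, 1998), 2000.
\bibitem[KR]{KR} K. Kawasetsu, D. Ridout, Relaxed highest-weight modules II:
classifications for affine vertex algebras, arXiv:1906.02935.
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, Tensor structures arising from affine
Lie algebras, I--IV, J. Amer. Math. Soc. 6 (1993) and 7 (1994).
\bibitem[Li]{Li} H. Li, The physics superselection principle in vertex
operator algebra theory, J. Algebra 196 (1997), 436--457.
\bibitem[Lu1]{Lu1} G. Lusztig, Some examples of square integrable
representations of semisimple $p$-adic groups, Trans. Amer. Math. Soc. 277
(1983).
\bibitem[Lu2]{Lu2} G. Lusztig, Hecke Algebras with Unequal Parameters, CRM
Monograph Series 18, Amer. Math. Soc., 2003.
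\bibitem[LX]{LX} G. Lusztig, N. Xi, Canonical left cells in affine Weyl
groups, Adv. Math. 72 (1988).
\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of
moderate growth and applications to vertex operator algebras,
arXiv:2611.17732.
\bibitem[MY]{MY} R. McRae, J. Yang, The non-semisimple Kazhdan--Lusztig
category for affine $\mathfrak{sl}_2$ at admissible levels, arXiv:2312.01088.
\bibitem[Mi]{Mi} M. Miyamoto, $C_1$-cofiniteness and fusion products for
vertex operator algebras, in: Conformal Field Theories and Tensor Categories,
Springer, 2014.
\bibitem[Mo]{Mo} Y. Moriwaki, Vertex operator algebra and parenthesized braid
operad, arXiv:2209.10443.
\bibitem[O]{O} V. Ostrik, Tensor ideals in the category of tilting modules,
Transform. Groups 2 (1997).
\bibitem[P]{P} O. Per\v se, Vertex operator algebras associated to type $B$
affine Lie algebras on admissible half-integer levels, arXiv:math/0512129.
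\bibitem[RW]{RW} A. Rocha-Caridi, N. Wallach, Projective modules over graded
Lie algebras I, Math. Z. 180 (1982).
\bibitem[RJ]{RJ} M. Rosso, V. Jones, On the invariants of torus knots derived
from quantum groups, J. Knot Theory Ramifications 2 (1993).
\bibitem[SYZ]{SYZ} P. Shan, W. Yan, Q. Zhao, Affine vertex algebras and an
affine analog of Barbasch--Vogan's construction, arXiv:2608.00428.
\end{thebibliography}

\end{document}
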